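\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{assumption}{Assumption}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Prob}{\mathbb P}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\TV}{TV}

\begin{document}

\title{The minimax rate for estimating the spectrum\\ of a covariance matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the minimax rate for estimating the eigenvalues of a $d\times d$ covariance matrix of bounded operator norm from $n$ independent observations. In the normalized $\ell_q$-distance the rate is
\[
\min\Big\{1,\ \sqrt{d/n},\ q\,\frac{\log(1+\sqrt{d/n})}{\log d}\Big\}
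\]
for all $n\ge1$, $d\ge2$ and $q\in[1,\infty]$, up to constants that depend on none of these quantities. The estimator is built from traces of products of rank-one tensors taken from different blocks of the sample. It does not depend on $q$ and requires only a fourth moment condition, while the lower bound holds already for Gaussian data. For fixed $q<\infty$ the rate is $1/\log d$ when $n$ is proportional to $d$, and the sample eigenvalues can be improved by a factor $\log d$ for every $n\ge d$. We also obtain the sample complexity at every accuracy, and estimates of the distance from any orthogonally invariant hypothesis.
\end{abstract}

\section{Introduction}

The eigenvalues of a covariance matrix $\Sigma$ govern principal component analysis, shrinkage estimation and the risk of regularized regression. If the dimension $d$ is comparable to the sample size $n$, the eigenvalues of the sample covariance matrix are inconsistent for them (Marchenko and Pastur, 1967). It is therefore a basic question how accurately the population eigenvalues can be recovered.

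There is a large literature on consistent procedures. El Karoui (2008) proposed to invert the Marchenko--Pastur equation. Mestre (2008) used contour integrals for separated clusters of eigenvalues, and Rao et al.\ (2008) and Bai et al.\ (2010) used moments for spectra with finitely many distinct values. Ledoit and Wolf (2015) established consistency in the normalized $\ell_2$-distance when $d/n$ converges. Rates for smooth trace functionals of $\Sigma$ can be found in Koltchinskii (2024).

Less is known about rates for the spectrum itself. The closest work is that of Kong and Valiant (2017), who estimated $\Tr\Sigma^k$ by cycle statistics and recovered the eigenvalues by moment matching. They showed that consistency in the normalized $\ell_1$-distance is possible even for certain $n=o(d)$. Their bound for the $k$-th moment carries a factor $k^{O(k)}$, which leads to an error of order $\log\log d/\log d$ for $n\asymp d$. For $n$ much larger than $d$, the best guarantee we know is the order $\sqrt{d/n}$ of the sample eigenvalues. In the related model of a matrix observed in additive Gaussian noise, Th\'epaut and Verzelen (2024) found the rates for Schatten norms and singular values up to logarithmic factors. For the covariance problem with $n\asymp d$ a logarithm is the entire rate, and to our knowledge the minimax rate has remained open.

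In this paper we determine that rate for all sample sizes, dimensions and $\ell_q$-losses. Our approach resembles the method of van Delft, Characiejus and Dette (2017) for testing stationarity of functional time series, which has a scalar predecessor in Dette et al.\ (2011). These authors estimate the squared Hilbert--Schmidt norm of a spectral density operator without estimating the operator. They average inner products of raw periodogram tensors with \emph{different} indices, so that the noise in the individual tensors causes no bias, and they control the fluctuations by a trace formula for cumulants. We use similar products of a growing number of tensors. Cycle statistics of this kind also appear in Li et al.\ (2014) and Kong and Valiant (2017), and unbiased estimation of Taylor terms from separate blocks is used by Koltchinskii and Li (2023).

Two new tools yield the sharp rate. The first is Theorem \ref{thm:var}, which bounds the variance of the estimator of $\Tr p(\Sigma)$, for a polynomial $p$ of large degree, in terms of the derivatives of $p$ and without a factorial loss. The second is an exact reduction of the lower bound to a model with one spike, obtained by changing orthogonal spikes one at a time (Lemma \ref{lem:hybrid}). The remaining ingredients are adapted from earlier work. Priors with matching moments go back to Lepski et al.\ (1999), Cai and Low (2011) and Wu and Yang (2019), and Th\'epaut and Verzelen (2024) combined them with sums of random rank-one matrices. Moment comparison in Wasserstein distance is used by Han et al.\ (2018), Rigollet and Weed (2019) and Musco et al.\ (2025).

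Section \ref{sec2} introduces the model and the estimator. Section \ref{sec3} states the minimax result and discusses computation and some applications. The main steps of the proof are given in Section \ref{sec4}, and the more technical lemmas are proved in the Appendix.

\section{An estimator of the spectrum}\label{sec2}

\subsection{Notation and the model}

The space $\mathbb S_d$ of symmetric $d\times d$ matrices carries the inner product $\langle A,B\rangle_{HS}=\Tr(AB)$ and the norm $\|\cdot\|_{HS}$. We write $x\otimes x=xx^\top$ and $(M)_r=M(M-1)\cdots(M-r+1)$. The Chebyshev polynomials are denoted by $T_j$, and $W_q$ is the Wasserstein distance of order $q$ on $\R$. Logarithms are natural. The letters $c,C$ denote positive absolute constants which may change from line to line.

We observe independent copies $X_1,\dots,X_n$ of a centered random vector $X\in\R^d$, $d\ge2$, with covariance matrix $\Sigma$.

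\begin{assumption}\label{ass}
We have $0\preceq\Sigma\preceq I$ and, for a given constant $\kappa\ge2$,
\begin{equation}\label{eq:kappa}
\Var\langle A,X\otimes X\rangle_{HS}\le\kappa\|A\|_{HS}^2\qquad\text{for all }A\in\mathbb S_d .
\end{equation}
\end{assumption}

Any other known bound on $\Sigma$ reduces to this one by scaling. Suppose that $X=BZ$, where $BB^\top=\Sigma$ and $Z$ has independent standardized entries with $\E Z_i^4\le\beta$. This is the model of Kong and Valiant (2017). For $A'=B^\top AB$ we have
\[
\Var(Z^\top A'Z)=2\sum_{i\ne j}(A'_{ij})^2+\sum_i(\E Z_i^4-1)(A'_{ii})^2 ,
\]
so \eqref{eq:kappa} holds with $\kappa=\max\{2,\beta-1\}$. In particular $\kappa=2$ for Gaussian data.

The vector $\lambda=\lambda(\Sigma)$ of ordered eigenvalues belongs to $\Lambda=\{x\in\R^d:1\ge x_1\ge\dots\ge x_d\ge0\}$. The loss is
\[
\ell_q(x,y)=\Big(\frac1d\sum_{i=1}^d|x_i-y_i|^q\Big)^{1/q},\qquad \ell_\infty(x,y)=\max_i|x_i-y_i| .
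\]
For $x,y\in\Lambda$ this is the $W_q$-distance between the empirical distributions of their coordinates. Throughout we put
\begin{equation}\label{eq:par}
\sigma=\sqrt{d/n},\qquad s=10\sqrt\kappa\,\sigma,\qquad \tau=\frac{s}{1+s},\qquad k=\Big\lfloor\frac{\log d}{16\log(1+s)}\Big\rfloor .
\end{equation}
Note that $\tau\le\log(1+s)$.

\subsection{Products of tensors from different blocks}

We first record a crude estimator, which only serves to localize the eigenvalues.

\begin{lemma}\label{lem:pilot}
Under Assumption \ref{ass} there is an estimator $\tilde\lambda\in\Lambda$ with $\E\,\ell_\infty(\tilde\lambda,\lambda)^2\le C\tau^2$.
\end{lemma}

If $k=0$ we take $\hat\lambda=\tilde\lambda$. Otherwise we form $M=2k$ disjoint blocks of $N=\lfloor n/M\rfloor$ observations (Lemma \ref{lem:cheb} shows that $M\le n$). Let $S_b$ be the average of $X_t\otimes X_t$ over block $b$. None of the $S_b$ needs to be close to $\Sigma$. Since they are independent, however, the matrices
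\[
V_0=I,\qquad V_l=\frac1{(M)_l}\sum_{b_1,\dots,b_l\ \text{distinct}}S_{b_1}S_{b_2}\cdots S_{b_l}\quad(1\le l\le M)
\]
satisfy $\E V_l=\Sigma^l$. The statistic $\Tr V_2$ is an average of inner products $\langle S_b,S_{b'}\rangle_{HS}$ with $b\ne b'$, and is the analogue of the statistic of van Delft et al.\ (2017). For a polynomial $p(x)=\sum_lc_lx^l$ of degree at most $k$ we obtain an unbiased estimator of $d^{-1}\Tr p(\Sigma)$,
\begin{equation}\label{eq:Fhat}
\hat F(p)=\frac1d\sum_lc_l\Tr V_l .
\end{equation}
We use the polynomials $p_j(x)=T_j(x/2)$. For $x\in\Lambda$ define
\[
\mu_j(x)=\frac1d\sum_{i=1}^dp_j(x_i),\qquad D(x)=\Big(\sum_{j=1}^k\frac{(\mu_j(x)-\hat F(p_j))^2}{j^2}\Big)^{1/2}.
\]
The estimator $\hat\lambda$ is a measurable minimizer over the compact set $\Lambda$ of the continuous function
\begin{equation}\label{eq:H}
H(x)=\frac{D(x)}{\tau^{1/2}d^{-7/8}}+\frac{\ell_\infty(x,\tilde\lambda)}{\tau}.
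\end{equation}

\section{Minimax optimality and statistical applications}\label{sec3}

Define
\[
\rho_q(n,d)=\min\Big\{1,\ \sigma,\ q\,\frac{\log(1+\sigma)}{\log d}\Big\},\qquad 1\le q\le\infty .
\]
The following theorem is our main result. It is proved in Section \ref{sec4}.

\begin{thm}\label{thm:main}
There are absolute constants $c,C>0$ such that the following holds for all $n\ge1$, $d\ge2$ and $q\in[1,\infty]$.
\begin{enumerate}
\item[(i)] Under Assumption \ref{ass} we have $\E\,\ell_q(\hat\lambda,\lambda)\le C\sqrt\kappa\,\rho_q(n,d)$.
\item[(ii)] If the observations are $N(0,\Sigma)$, then every estimator $\check\lambda$ satisfies
\[
\sup_{0\preceq\Sigma\preceq I}\E\,\ell_q(\check\lambda,\lambda(\Sigma))\ge c\,\rho_q(n,d).
\]
\end{enumerate}
\end{thm}

For fixed $q<\infty$ and $n\asymp d$ the minimax rate is thus $1/\log d$. For fixed $q<\infty$ and $n\ge d$ it is $\sqrt{d/n}/\log d$. By comparison, for Gaussian data with $\Sigma=I$ the sample eigenvalues have root mean square $\ell_2$-error $\sqrt{(d+1)/n}$. The gain decreases with $q$ and disappears at $q\asymp\log d$, where the familiar rate $\min\{1,\sqrt{d/n}\}$ for the operator norm takes over.

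Since $\log(1+\sigma)/\log d\le2\sigma$, solving $\rho_1\asymp\varepsilon$ for $n$ gives the sample complexity.

\begin{cor}
Let $n(\varepsilon,d)$ be the smallest sample size for which the Gaussian minimax $\ell_1$-risk is at most $\varepsilon$. For $0<\varepsilon\le c$,
\[
\frac{d}{(d^{C\varepsilon}-1)^2}\le n(\varepsilon,d)\le\Big\lceil\frac{d}{(d^{c\varepsilon}-1)^2}\Big\rceil .
\]
In particular, $n(\varepsilon,d)\asymp d/(\varepsilon\log d)^2$ for $\varepsilon\le c/\log d$, and $n(\varepsilon,d)=d^{1-\Theta(\varepsilon)}$ for $C/\log d\le\varepsilon\le c$.
\end{cor}

\subsection{The choice of $k$ and computation}

The choice \eqref{eq:par} balances two errors. Knowledge of $k$ moments determines the spectrum up to an error of order $q/k$. On the other hand, the noise in the $k$-th Chebyshev moment is amplified by the factor $(1+s)^k$, and we keep this factor below $d^{1/16}$. We have not optimized the constants.

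If $n\le C_0d$ for a fixed $C_0$, the rate can be attained with polynomially many arithmetic operations, with constants depending on $C_0$. In this case $M=O(\log d)$. As in colour coding (Alon et al., 1995), put $P_\emptyset=I$ and $P_B=\sum_{b\in B}P_{B\setminus\{b\}}S_b$ for $B\subseteq\{1,\dots,M\}$. Then $V_l=(M)_l^{-1}\sum_{|B|=l}P_B$, so at most $M2^M$ matrix products are needed.

No localization is required in this regime. We extend $\mu_j$ and $D$ linearly in the empirical distribution to probability measures, and minimize $D$ over measures on the grid $\{0,1/d,\dots,1\}$. This is a convex quadratic program. As $p_j$ is $j$-Lipschitz on $[0,1]$, rounding $\lambda$ to the grid changes $D$ by at most $\sqrt k/d$. By Lemma \ref{lem:cheb} and the last assertion of Lemma \ref{lem:smooth}, the minimizer has expected $W_q$-error at most $Cq/k+Cd^{-7/(8q)}$. Averaging its quantile function over the intervals $((i-1)/d,i/d]$ gives a vector whose $\ell_q$-error is no larger, by Jensen's inequality. For $n/d\to\infty$ we make no claim about computational efficiency.

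\subsection{Statistical applications}

\begin{itemize}
\item[(a)] By Markov's inequality, the $\ell_q$-ball around $\hat\lambda$ of radius $C\sqrt\kappa\rho_q/\gamma$ is a confidence set for $\lambda$ of level $1-\gamma$.

\item[(b)] All Lipschitz spectral statistics are estimated simultaneously:
\[
\E\sup_{\mathrm{Lip}(g)\le1}\Big|\frac1d\sum_ig(\hat\lambda_i)-\frac1d\Tr g(\Sigma)\Big|\le C\sqrt\kappa\,\rho_1(n,d).
\]

\item[(c)] Let $\mathcal C\subset\mathbb S_d$ be a nonempty set that is invariant under orthogonal conjugation. Examples are the multiples of the identity, the matrices of a given rank, and the spiked covariance matrices. Let $m_q(\mathcal C)$ be the distance from $\Sigma$ to $\mathcal C$ in the Schatten $q$-norm, divided by $d^{1/q}$. By the Lidskii--Mirsky inequality (Bhatia, 1997, Chapters III and IV), $m_q(\mathcal C)=\inf_{A\in\mathcal C}\ell_q(\lambda,\lambda(A))$. The plug-in estimator therefore satisfies
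\[
\E\sup_{\mathcal C}|\hat m_q(\mathcal C)-m_q(\mathcal C)|\le C\sqrt\kappa\,\rho_q(n,d).
\]
Rejecting for $\hat m_q(\mathcal C)>\delta+C\sqrt\kappa\rho_q/\gamma$ gives a level $\gamma$ test of the hypothesis $m_q(\mathcal C)\le\delta$.
\end{itemize}

\section{Proof of Theorem \ref{thm:main}}\label{sec4}

\subsection{The upper bound}

The central step is a variance bound for \eqref{eq:Fhat}. Put $B_r(p)=\sup_{[0,1]}|p^{(r)}|/r!$.

\begin{thm}\label{thm:var}
Let Assumption \ref{ass} hold, let $M\le n$, and let $p$ have degree at most $M/2$. Then
\[
\Var\hat F(p)\le\frac2{d^2}\sum_{r=1}^{\deg p}r\,B_r(p)^2\Big(\frac{2\kappa(d+2r)}n\Big)^r .
\]
\end{thm}

The proof uses the following count, which is established in the Appendix. Let $G_1,G_2,\dots$ be independent standard Gaussian elements of $\mathbb S_d$, so that
\begin{equation}\label{eq:goe}
\E\,(G_b)_{ij}(G_b)_{i'j'}=\tfrac12(\delta_{ii'}\delta_{jj'}+\delta_{ij'}\delta_{ji'}).
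\end{equation}
Sums over $\pi$ run through the permutations of $\{1,\dots,r\}$.

\begin{lemma}\label{lem:count}
For $r\ge1$,
\[
Q_r:=\E\Big(\sum_\pi\Tr(G_{\pi(1)}\cdots G_{\pi(r)})\Big)^2\le r!\,2r\,2^{-r}(d+2r)^r .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:var}]
Condition \eqref{eq:kappa} is invariant under rotations, so we may assume that $\Sigma$ is diagonal. Write $S_b=\Sigma+E_b$ and expand the products in $V_l$. A term with factors $E_b$ in $r$ given positions does not depend on the other $l-r$ block indices, which can be chosen in $(M)_l/(M)_r$ ways. Hence
\begin{equation}\label{eq:hoeff}
d\,\hat F(p)-\Tr p(\Sigma)=\sum_{r=1}^{\deg p}\frac1{(M)_r}\sum_{b_1<\dots<b_r}\Psi_r(E_{b_1},\dots,E_{b_r}),
\end{equation}
where $\Psi_r(A_1,\dots,A_r)=\sum_\pi\Phi_r(A_{\pi(1)},\dots,A_{\pi(r)})$ and
\[
\Phi_r(A_1,\dots,A_r)=\sum_{l\ge r}c_l\sum_{a_0+\dots+a_r=l-r}\Tr(\Sigma^{a_0}A_1\Sigma^{a_1}\cdots A_r\Sigma^{a_r}).
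\]
The divided difference of $x^l$ at nodes $x_0,\dots,x_r$ equals $\sum_{a_0+\dots+a_r=l-r}x_0^{a_0}\cdots x_r^{a_r}$. Therefore
\begin{equation}\label{eq:divdiff}
\Phi_r(A_1,\dots,A_r)=\sum_{i_1,\dots,i_r}p[\lambda_{i_1},\dots,\lambda_{i_r},\lambda_{i_1}]\,(A_1)_{i_1i_2}(A_2)_{i_2i_3}\cdots(A_r)_{i_ri_1}.
\end{equation}
By the mean value theorem for divided differences, each coefficient is at most $B_r(p)$ in absolute value.

The $E_b$ are independent and centered, and $\Psi_r$ is multilinear. Terms in \eqref{eq:hoeff} that belong to different sets of blocks are thus uncorrelated. Identify $\Psi_r$ with an element $\psi$ of $\mathbb S_d^{\otimes r}$, and let $\Gamma$ be the covariance operator of $E_1$ on $\mathbb S_d$. By \eqref{eq:kappa} the operator norm of $\Gamma$ is at most $\kappa/N$, so
\[
\E\Psi_r(E_1,\dots,E_r)^2=\langle\psi,\Gamma^{\otimes r}\psi\rangle\le(\kappa/N)^r\|\psi\|^2=(\kappa/N)^r\,\E\Psi_r(G_1,\dots,G_r)^2 .
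\]
Expand the last square by \eqref{eq:divdiff}. The expectation of each monomial is a product of covariances \eqref{eq:goe} and is nonnegative. We may therefore replace every coefficient by $B_r(p)$, which gives $\E\Psi_r(G_1,\dots,G_r)^2\le B_r(p)^2Q_r$. By Lemma \ref{lem:count},
\[
d^2\Var\hat F(p)\le\sum_r\frac{\binom Mr}{(M)_r^2}\Big(\frac\kappa N\Big)^rB_r(p)^2Q_r\le\sum_r\frac{2rB_r(p)^2}{(M)_r}\Big(\frac{\kappa(d+2r)}{2N}\Big)^r .
\]
The claim follows from $(M)_r\ge(M/2)^r$ and $MN\ge n/2$.
\end{proof}

The next lemma applies this bound to the polynomials $p_j$. The one after it converts moment errors into eigenvalue errors. Both are proved in the Appendix.

\begin{lemma}\label{lem:cheb}
Let $k\ge1$. Then $2k\le n$ and, under Assumption \ref{ass}, $\E D(\lambda)^2\le4\tau d^{-7/4}$.
\end{lemma}

\begin{lemma}\label{lem:smooth}
There is an absolute constant $C_1$ with the following property. Let $k\ge1$, $1\le q<\infty$ and $\eta=\min\{\pi,C_1q/k\}$. For $x,x'\in\Lambda$ put $w=\ell_\infty(x,x')$ and $\Delta^2=\sum_{j=1}^kj^{-2}(\mu_j(x)-\mu_j(x'))^2$. Then, for every $h>0$,
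\[
\ell_q(x,x')\le4\eta+2w^{1-1/q}\Big(\sqrt{2dh}\,\Delta+\frac{w(w+\eta)}h\Big)^{1/q}.
\]
Moreover, any two probability measures on $[0,1]$ are at $W_q$-distance at most $4\eta+C\Delta^{1/q}$, where $\Delta$ is defined in the same way from their integrals of $p_1,\dots,p_k$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
We have $\tau\le10\sqrt\kappa\min\{1,\sigma\}$ and $\log(1+s)\le10\sqrt\kappa\log(1+\sigma)$. It therefore suffices to prove
\begin{equation}\label{eq:goal}
\E\,\ell_q(\hat\lambda,\lambda)\le C\min\{\tau,\ q\log(1+s)/\log d\}.
\end{equation}
If $k=0$, the minimum is at least $\tau/16$, and \eqref{eq:goal} follows from Lemma \ref{lem:pilot}.

Let $k\ge1$ and $Y=1+H(\lambda)$. Lemmas \ref{lem:pilot} and \ref{lem:cheb} give $\E Y^2\le C$. Since $H(\hat\lambda)\le H(\lambda)$, the triangle inequality shows that the quantities in Lemma \ref{lem:smooth} for the pair $(\lambda,\hat\lambda)$ satisfy
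\[
w\le2Y\tau,\qquad\Delta\le2Y\tau^{1/2}d^{-7/8}.
\]
The first inequality gives $\E\,\ell_q(\hat\lambda,\lambda)\le C\tau$ for all $q$. This proves \eqref{eq:goal} for $q>\log d$, where the minimum equals $\tau$.

Now let $q\le\log d$. From $1/k\le32\log(1+s)/\log d$ we obtain $\eta\le Cq\log(1+s)/\log d$. We also have $\eta\le C\tau$: for $s\le1$ this follows from $\log(1+s)\le2\tau$, and for $s>1$ from $\eta\le\pi\le2\pi\tau$. With $h=\tau\sqrt d$,
\[
\sqrt{2dh}\,\Delta+\frac{w(w+\eta)}h\le3Y\tau d^{-1/8}+CY^2\tau d^{-1/2}.
\]
Lemma \ref{lem:smooth} now yields $\ell_q(\hat\lambda,\lambda)\le4\eta+CY^2\tau d^{-1/(8q)}$. As $d^{-1/(8q)}\le8q/\log d$ and $\tau\le\log(1+s)$, taking expectations proves \eqref{eq:goal}.
\end{proof}

\subsection{The lower bound}

We construct two priors on $\Sigma$ whose spectra are far apart but whose sample distributions are close. Put
\[
m=\lfloor d/2\rfloor,\qquad\alpha=\tfrac14\min\{1,\sigma\},\qquad\bar\sigma=\max\{\sigma,e\},\qquad K=\Big\lceil\frac{2\log d}{\log\bar\sigma}\Big\rceil .
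\]
For a probability measure $\nu$ on $[-1,1]$, draw $\zeta_1,\dots,\zeta_m$ independently from $\nu$. Independently of these, draw a uniformly distributed orthonormal system $u_1,\dots,u_m$ in $\R^d$, and set
\begin{equation}\label{eq:prior}
\Sigma=\frac12\Big(I+\alpha\sum_{i=1}^m\zeta_i\,u_i\otimes u_i\Big).
\end{equation}
The eigenvalues of $\Sigma$ are the numbers $(1+\alpha\zeta_i)/2$ together with $d-m$ copies of $1/2$. In particular $0\preceq\Sigma\preceq I$. Let $\Prob_\nu$ be the marginal law of $n$ observations from $N(0,\Sigma)$.

\begin{lemma}\label{lem:hybrid}
Let $d$ be at least a sufficiently large absolute constant $d_0$, and let $n\ge\sqrt d$. If $\nu_0$ and $\nu_1$ have the same moments of all orders below $K$, then $\TV(\Prob_{\nu_0},\Prob_{\nu_1})\le1/d$.
\end{lemma}

\begin{proof}
Let $\Prob^{(i)}$ be the law of the sample when $\zeta_1,\dots,\zeta_i$ are drawn from $\nu_1$ and the other $\zeta_l$ from $\nu_0$. It suffices to show that $\TV(\Prob^{(i-1)},\Prob^{(i)})\le2d^{-2}$ for $1\le i\le m$.

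Condition on $(\zeta_l,u_l)_{l\ne i}$, whose law is the same in both experiments. Let $\mathcal V$ be the orthogonal complement of $\{u_l:l\ne i\}$. It has dimension $d'=d-m+1\ge d/2$, and $u_i$ is uniform on its unit sphere. The matrix \eqref{eq:prior} is block diagonal with respect to $\mathcal V\oplus\mathcal V^\perp$, and its block on $\mathcal V^\perp$ does not involve $(\zeta_i,u_i)$. The projections of the data on $\mathcal V^\perp$ are therefore independent of the projections on $\mathcal V$, and have the same law in both experiments. After multiplication by $\sqrt2$, the projections on $\mathcal V$ form a sample from $N(0,I_{d'}+a\,u\otimes u)$, with $u$ uniform on the sphere and $a=\alpha\zeta_i$. It remains to compare the two mixtures in this model with one spike.

Let $\mathcal L_a$ be the likelihood ratio of such a sample, averaged over $u$, with respect to $N(0,I_{d'})^{\otimes n}$. Write $\E_0$ for expectation under the latter law. For symmetric $A,B$ of operator norm at most $1/4$, the Gaussian densities satisfy
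\[
\int\frac{\varphi_{I+A}\,\varphi_{I+B}}{\varphi_I}=\det(I-AB)^{-1/2}.
\]
This is the usual second moment calculation for spiked models; compare Onatski et al.\ (2013) and Cai et al.\ (2015). For independent uniform unit vectors $u,v$ we have $\E\langle u,v\rangle^{2j}=\prod_{l<j}(1+2l)/(d'+2l)$, where $l$ starts at $0$. The binomial series then gives, for $|a|,|b|\le1/4$,
\[
\E_0\mathcal L_a\mathcal L_b=\E(1-ab\langle u,v\rangle^2)^{-n/2}=\sum_{j\ge0}\gamma_j(ab)^j,\qquad
\gamma_j=\prod_{l<j}\frac{(n+2l)(1+2l)}{(2+2l)(d'+2l)} .
\]
Put $\omega_l=\alpha^2(n+2l)/(d'+2l)$. Since the moments of order below $K$ agree,
\[
\E_0\Big(\int\mathcal L_{\alpha z}\,d(\nu_0-\nu_1)(z)\Big)^2=\sum_{j\ge K}\gamma_j\alpha^{2j}\Big(\int z^j\,d(\nu_0-\nu_1)\Big)^2\le4\sum_{j\ge K}\prod_{l<j}\omega_l .
\]
For every $l$ we have $\omega_l\le\alpha^2\max\{1,2/\sigma^2\}\le1/8<e^{-2}$. For $d\ge d_0$ we also have $2K\le\sqrt d\le n$, so that $\omega_l\le4\alpha^2/\sigma^2\le\sigma^{-2}$ for $l<K$. Thus $\omega_l\le\bar\sigma^{-2}$ for $l<K$, and the right-hand side is at most
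\[
4\cdot\tfrac87\,\bar\sigma^{-2K}\le5d^{-4}.
\]
By the Cauchy--Schwarz inequality the conditional total variation distance is at most $\tfrac12\sqrt5\,d^{-2}$. Averaging over the conditioning variables completes the proof.
\end{proof}

The two measures are supplied by the following lemma, which is proved in the Appendix.

\begin{lemma}\label{lem:priors}
For every integer $K\ge1$ and every $L\in(0,1/2]$ there are probability measures $\nu_0,\nu_1$ on $[-1,1]$ with the same moments of all orders below $K$, such that $\nu_0((-L,L))=0$ and $\nu_1(\{0\})\ge e^{-2KL}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
First let $d\ge d_0$ and $n\ge\sqrt d$. Then $\bar\sigma\le d^{1/4}$, so $K\le3\log d/\log\bar\sigma$. Put
\[
q_*=\min\{q,\ K/2,\ (\log d)/4\},\qquad L=q_*/K,
\]
and take $\nu_0,\nu_1$ from Lemma \ref{lem:priors}. Then $\epsilon:=\nu_1(\{0\})\ge e^{-2q_*}\ge d^{-1/2}$.

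Let $\Lambda_0\subset\Lambda$ consist of the vectors with exactly $d-m$ coordinates at distance less than $\alpha L/2$ from $1/2$. Let $\Lambda_1\subset\Lambda$ consist of the vectors with at least $d-m+\epsilon m/2$ coordinates equal to $1/2$. Under the first prior, $\lambda\in\Lambda_0$ almost surely. Under the second, Chebyshev's inequality gives $\lambda\in\Lambda_1$ with probability at least $1-4/(\epsilon m)\ge1-12/\sqrt d$.

If $x\in\Lambda_0$ and $x'\in\Lambda_1$, then $|x_i-x_i'|\ge\alpha L/2$ for at least $\epsilon m/2$ indices. Since $m\ge d/3$ and $q_*\le q$,
\[
\ell_q(x,x')\ge\frac{\alpha L}2\Big(\frac{\epsilon}{6}\Big)^{1/q}\ge\frac{\alpha L}{12e^2}=:\delta .
\]
Given an estimator $\check\lambda$, decide for the prior whose set $\Lambda_i$ is nearer to $\check\lambda$ in $\ell_q$. By Lemma \ref{lem:hybrid} the two error probabilities of this test sum to at least $1-1/d$. An error under prior $i$ with $\lambda\in\Lambda_i$ implies $\ell_q(\check\lambda,\lambda)\ge\delta/2$. The two Bayes risks therefore sum to at least
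\[
\frac\delta2\Big(1-\frac1d-\frac{12}{\sqrt d}\Big)\ge\frac\delta4,
\]
if $d_0$ is large enough. Finally,
\[
\alpha L\ge\frac{\min\{1,\sigma\}}4\min\Big\{\frac{q\log\bar\sigma}{3\log d},\ \frac1{12}\Big\}\ge c\,\rho_q(n,d),
\]
because $\min\{1,\sigma\}\log\bar\sigma\ge\tfrac12\log(1+\sigma)$. This proves the claim in the present case.

If $d\ge d_0$ and $n<\sqrt d$, we use that the minimax risk is nonincreasing in $n$. For large $d_0$ we have $\rho_q(\lceil\sqrt d\rceil,d)\ge1/5$, so the risk is at least a constant.

If $d<d_0$, compare $\Sigma=I/2$ with $\Sigma=(1+t)I/2$, where $t=(nd)^{-1/2}$. The Kullback--Leibler divergence of the second sample law from the first is $nd(t-\log(1+t))/2\le1/4$, and the two spectra are at distance $t/2$. Le Cam's two-point bound gives a risk of at least $ct=c\sigma/d\ge(c/d_0)\rho_q(n,d)$.
\end{proof}

\appendix
\section{Auxiliary results and further proofs}

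\subsection{Proof of Lemma \ref{lem:count}}

By exchangeability,
\[
Q_r=r!\sum_\pi\E\big[\Tr(G_1\cdots G_r)\Tr(G_{\pi(1)}\cdots G_{\pi(r)})\big].
\]
Expand the first trace over closed walks $(i_1,\dots,i_r)\in\{1,\dots,d\}^r$. Such a walk defines a multigraph with $r$ labelled edges, each consisting of two labelled half-edges. A vertex $v$ that is visited $n_v$ times carries $2n_v$ half-edges.

By \eqref{eq:goe}, the contribution of this walk to the sum over $\pi$ is $2^{-r}$ times the number of tours of the multigraph. Here a tour is an ordering and orientation of the $r$ edges in which, cyclically, each edge ends where the next one begins. A loop is counted with both orientations.

At each vertex a tour pairs every arriving half-edge with the next departing one. These pairings, together with the first oriented edge, determine the tour. There are thus at most $2r\prod_v(2n_v-1)!!$ tours, where $(-1)!!=1$. If $g_1,\dots,g_d$ are independent standard normal variables, then
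\[
\sum_{i_1,\dots,i_r}\prod_v(2n_v-1)!!=\E(g_1^2+\dots+g_d^2)^r=d(d+2)\cdots(d+2r-2)\le(d+2r)^r .
\]
This proves the lemma. \qed

\subsection{Proof of Lemma \ref{lem:cheb}}

The definition of $k$ gives
\begin{equation}\label{eq:kbound}
k\le\frac{\log d}{11s}\quad\text{if }s\le1,\qquad k\le\frac{\log d}{11}\quad\text{if }s>1 .
\end{equation}
In the first case $2k\le\sqrt n\le n$, because $\log d\le\sqrt d$ and $s\ge\sigma$. In the second case $k\ge1$ forces $\sigma\le d^{1/16}$, so $n\ge d^{7/8}\ge\log d\ge2k$.

Next we bound the derivatives of $p_j$. The function $\theta(z)=\arccos(z/2)$ is analytic for $|z|<2$ and real on $[0,1]$. For $|z|\le3/2$ it satisfies $|\theta'(z)|=|4-z^2|^{-1/2}\le1$. If $x\in[0,1]$ and $|z-x|\le R\le1/2$, it follows that $|p_j(z)|=|\cos j\theta(z)|\le e^{jR}$. Cauchy's estimate with $R=r/(2j)$ gives
\[
B_r(p_j)\le e^{r/2}(2j/r)^r\le4^r\binom jr,\qquad1\le r\le j .
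\]
By Theorem \ref{thm:var}, for $j\le k$,
\[
d^2\Var\hat F(p_j)\le\sum_{r=1}^j2r\binom jr^2\Big(\frac{32\kappa(d+2r)}n\Big)^r .
\]
The terms with $r\le d$ sum to at most
\[
2\Big(\sum_rr\binom jrs^r\Big)^2=2j^2s^2(1+s)^{2j-2}.
\]
Terms with $r>d$ occur only if $k>d$. By \eqref{eq:kbound} we then have $s\le1$ and $y:=esj/d\le1/4$. Using $\binom jr\le(ej/r)^r$, each such term is at most
\[
2r\Big(\frac{96\kappa e^2j^2}{nr}\Big)^r\le2r\,y^{2r}.
\]
These terms sum to at most $3y^2\le6j^2s^2$. Altogether $\Var\hat F(p_j)\le8j^2\tau^2(1+s)^{2j}d^{-2}$.

Now $\hat F(p_j)$ is unbiased for $\mu_j(\lambda)$. Moreover $(1+s)^{2k}\le d^{1/8}$ and $k\tau\le(\log d)/16$. Hence
\[
\E D(\lambda)^2\le8k\tau^2d^{-15/8}\le\tfrac12\tau d^{-15/8}\log d\le4\tau d^{-7/4},
\]
as claimed. \qed

\subsection{Proof of Lemma \ref{lem:smooth}}

\emph{A smoothing kernel.} We use a generalized Jackson kernel. Let $a=\lceil q\rceil+1\le3q$ and $b=\lfloor k/a\rfloor+1>k/a$. Let $\xi$ have the density $J$ on $[-\pi,\pi]$ that is proportional to $g^{2a}$, where
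\[
g(y)=\frac{\sin(by/2)}{b\sin(y/2)} .
\]
Then $J$ is an even trigonometric polynomial of degree $a(b-1)\le k$, so
\[
J(y)=\frac1{2\pi}\Big(1+2\sum_{j=1}^kr_j\cos jy\Big),\qquad|r_j|\le1 .
\]
For $|y|\le1/(b\sqrt a)$ we have $g(y)\ge1-(by)^2/24\ge1-1/(24a)$. This gives $\int g^{2a}\ge1/(b\sqrt a)$. From $|g(y)|\le\min\{1,\pi/(b|y|)\}$ and $2a-q-1\ge2$ we obtain $\int|y|^qg^{2a}\le2(\pi/b)^{q+1}$. Hence $\E|\xi|^q\le2\pi\sqrt a\,(\pi/b)^q$. For a suitable absolute constant $C_1$ this shows $(\E|\xi|^q)^{1/q}\le\eta$.

\emph{Reduction to the smoothed laws.} Put $\theta_i=\arccos(x_i/2)$ and $\theta_i'=\arccos(x_i'/2)$. Both sequences are nondecreasing, and
\[
\tfrac12|x_i-x_i'|\le|\theta_i-\theta_i'|\le w .
\]
Let $\iota$ be uniform on $\{1,\dots,d\}$ and independent of $\xi$. The map $f(y)=\arccos(\cos y)$ is $1$-Lipschitz on $\R$ and is the identity on $[0,\pi]$. Define $U=f(\theta_\iota+\xi)$ and $U'=f(\theta'_\iota+\xi)$. Then
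\[
|U-\theta_\iota|\le|\xi|,\qquad|U'-\theta_\iota'|\le|\xi|,\qquad|U-U'|\le w .
\]
The triangle inequality for $W_q$, applied to the laws of these variables, gives
\begin{equation}\label{eq:tri}
\ell_q(x,x')\le2W_q(\theta_\iota,\theta_\iota')\le4\eta+2W_q(U,U').
\end{equation}
Let $G$ be the difference of the distribution functions of $U$ and $U'$. Since $|U-U'|\le w$, their quantile functions differ by at most $w$. Therefore
\begin{equation}\label{eq:interp}
W_q(U,U')^q\le w^{q-1}W_1(U,U')=w^{q-1}\int_0^\pi|G| .
\end{equation}

\emph{Bounding $G$.} Extend $J$ periodically. On $[0,\pi]$ the variable $U$ has the density
\[
\frac1d\sum_i\big(J(y-\theta_i)+J(y+\theta_i)\big)=\frac1\pi\Big(1+2\sum_{j=1}^kr_j\mu_j(x)\cos jy\Big).
\]
It follows that
\[
G(y)=\frac2\pi\sum_{j=1}^kr_j\big(\mu_j(x)-\mu_j(x')\big)\frac{\sin jy}j,\qquad\int_0^\pi G^2\le\Delta^2 .
\]
Let $\mathcal A$ be the set of $y\in[0,\pi]$ within distance $h$ of some $\theta_i$. Its measure is at most $2dh$, so $\int_{\mathcal A}|G|\le\sqrt{2dh}\,\Delta$.

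For any $y$, the number $|G(y)|$ is at most the probability that $y$ lies between $U$ and $U'$. If this happens for some $y\notin\mathcal A$, then $h<|y-\theta_\iota|\le|\xi|+w$. By Fubini's theorem and Markov's inequality,
\[
\int_{[0,\pi]\setminus\mathcal A}|G|\le\E\big[|U-U'|\,\mathbf 1\{|\xi|+w>h\}\big]\le\frac{w(w+\eta)}h .
\]
Together with \eqref{eq:tri} and \eqref{eq:interp} this proves the first assertion.

For two arbitrary probability measures on $[0,1]$, smooth their images under $x\mapsto\arccos(x/2)$ in the same way. The bound \eqref{eq:tri} and the formula for $G$ remain valid. In \eqref{eq:interp} replace $w$ by $\pi$, and use $\int_0^\pi|G|\le\sqrt\pi\,\Delta$. This gives the second assertion. \qed

\subsection{Proof of Lemma \ref{lem:pilot}}

If $s>1$, then $\tau>1/2$ and $\tilde\lambda=0$ suffices. Let $s\le1$, so that $n\ge200d$. We use the standard combination of a median of means with a net (Lugosi and Mendelson, 2019).

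Let $\mathcal N$ be a $1/4$-net of the unit sphere with at most $9^d$ points. Every $A\in\mathbb S_d$ has operator norm at most $2\max_{v\in\mathcal N}|v^\top Av|$. Form $2d+1$ blocks of equal size at least $n/(6d)$, and let $\hat m(v)$ be the median of the block averages of $\langle v,X_t\rangle^2$.

By \eqref{eq:kappa} and Chebyshev's inequality, a block average deviates from $v^\top\Sigma v$ by more than $t\sqrt\kappa\sigma$ with probability at most $6/t^2$. The median can do so only if at least $d+1$ blocks do. Hence $Z=\max_{v\in\mathcal N}|\hat m(v)-v^\top\Sigma v|$ satisfies
\[
\Prob(Z>t\sqrt\kappa\sigma)\le9^d\,2^{2d+1}(6/t^2)^{d+1}\le(216/t^2)^{3}\qquad\text{for }t^2\ge216 .
\]
It follows that $\E Z^2\le C\kappa\sigma^2\le C\tau^2$.

Let $\tilde\Sigma$ minimize $\max_{v\in\mathcal N}|\hat m(v)-v^\top Av|$ over $0\preceq A\preceq I$. Then $\tilde\Sigma-\Sigma$ has operator norm at most $4Z$. By Weyl's inequality, $\tilde\lambda=\lambda(\tilde\Sigma)$ has the required property. \qed

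\subsection{Proof of Lemma \ref{lem:priors}}

Let $\mathcal E=\{z:L\le|z|\le1\}$, and let $P$ be a polynomial of degree below $K$ with $|P|\le1$ on $\mathcal E$. Its even part is $R(z^2)$, where $\deg R\le K/2$ and $|R|\le1$ on $[L^2,1]$.

A polynomial of degree at most $j$ that is bounded by $1$ on $[-1,1]$ is bounded at any $y>1$ by $T_j(y)\le(y+\sqrt{y^2-1})^j$ (Rivlin, 1990). After an affine change of variables we apply this with $y=(1+L^2)/(1-L^2)$ and obtain
\[
|P(0)|=|R(0)|\le\Big(\frac{1+L}{1-L}\Big)^{K/2}\le e^{2KL}.
\]
By the Hahn--Banach and Riesz theorems there is a signed measure $\mu=\mu_+-\mu_-$ on $\mathcal E$, of total variation norm at most $e^{2KL}$, such that $\int P\,d\mu=P(0)$ for all polynomials of degree below $K$. Taking $P=1$ shows that
\[
z_0:=\mu_+(\mathcal E)=1+\mu_-(\mathcal E)\in[1,e^{2KL}].
\]
The measures $\nu_0=\mu_+/z_0$ and $\nu_1=(\delta_0+\mu_-)/z_0$ have the stated properties. \qed

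\section*{References}
\small
\begin{description}\itemsep0pt
\item Alon, N., Yuster, R. and Zwick, U. (1995). Color-coding. \emph{J. ACM} 42.
\item Bai, Z., Chen, J. and Yao, J. (2010). On estimation of the population spectral distribution from a high-dimensional sample covariance matrix. \emph{Aust. N. Z. J. Stat.} 52.
\item Bhatia, R. (1997). \emph{Matrix Analysis}. Springer.
\item Cai, T. T. and Low, M. G. (2011). Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. \emph{Ann. Statist.} 39.
\item Cai, T. T., Ma, Z. and Wu, Y. (2015). Optimal estimation and rank detection for sparse spiked covariance matrices. \emph{Probab. Theory Related Fields} 161.
\item Dette, H., Preu\ss, P. and Vetter, M. (2011). A measure of stationarity in locally stationary processes with applications to testing. \emph{J. Amer. Statist. Assoc.} 106.
\item El Karoui, N. (2008). Spectrum estimation for large dimensional covariance matrices using random matrix theory. \emph{Ann. Statist.} 36.
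\item Han, Y., Jiao, J. and Weissman, T. (2018). Local moment matching: a unified methodology for symmetric functional estimation and distribution estimation under Wasserstein distance. \emph{COLT}.
\item Koltchinskii, V. (2024). Estimation of trace functionals and spectral measures of covariance operators in Gaussian models. Preprint.
\item Koltchinskii, V. and Li, M. (2023). Functional estimation in high-dimensional and infinite-dimensional models. Preprint.
\item Kong, W. and Valiant, G. (2017). Spectrum estimation from samples. \emph{Ann. Statist.} 45.
\item Ledoit, O. and Wolf, M. (2015). Spectrum estimation: a unified framework for covariance matrix estimation and PCA in large dimensions. \emph{J. Multivariate Anal.} 139.
\item Lepski, O., Nemirovski, A. and Spokoiny, V. (1999). On estimation of the $L_r$ norm of a regression function. \emph{Probab. Theory Related Fields} 113.
\item Li, Y., Nguyen, H. L. and Woodruff, D. P. (2014). On sketching matrix norms and the top singular vector. \emph{SODA}.
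\item Lugosi, G. and Mendelson, S. (2019). Mean estimation and regression under heavy-tailed distributions: a survey. \emph{Found. Comput. Math.} 19.
\item Marchenko, V. A. and Pastur, L. A. (1967). Distribution of eigenvalues for some sets of random matrices. \emph{Mat. Sb.} 72.
\item Mestre, X. (2008). Improved estimation of eigenvalues and eigenvectors of covariance matrices using their sample estimates. \emph{IEEE Trans. Inform. Theory} 54.
\item Musco, C., Musco, C., Rosenblatt, L. and Singh, A. V. (2025). Sharper bounds for Chebyshev moment matching, with applications. \emph{COLT}.
\item Onatski, A., Moreira, M. J. and Hallin, M. (2013). Asymptotic power of sphericity tests for high-dimensional data. \emph{Ann. Statist.} 41.
\item Rao, N. R., Mingo, J. A., Speicher, R. and Edelman, A. (2008). Statistical eigen-inference from large Wishart matrices. \emph{Ann. Statist.} 36.
\item Rigollet, P. and Weed, J. (2019). Uncoupled isotonic regression via minimum Wasserstein deconvolution. \emph{Inf. Inference} 8.
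\item Rivlin, T. J. (1990). \emph{Chebyshev Polynomials}, 2nd ed. Wiley.
\item Th\'epaut, S. and Verzelen, N. (2024). Optimal estimation of Schatten norms of a rectangular matrix. \emph{Ann. Statist.} 52.
\item van Delft, A., Characiejus, V. and Dette, H. (2017). A nonparametric test for stationarity in functional time series. arXiv:1708.05248.
\item Wu, Y. and Yang, P. (2019). Chebyshev polynomials, moment matching, and optimal estimation of the unseen. \emph{Ann. Statist.} 47.
\end{description}

\end{document}
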